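# The dimension of every projection of a self-similar measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a formula for the Hausdorff dimension of every linear image of a self-similar measure on $\mathbb R^N$, with no separation condition. In particular, if the identity component of the rotation group acts irreducibly, then no projection of any rank is exceptional. The formula answers two questions of Algom and Shmerkin. The main tool is a sharp restricted projection theorem for exact-dimensional measures, valid for every analytic family of linear maps. Its proof starts from the additive relation that Wang and Zakharov found in sticky Kakeya configurations.

## 1. Introduction

For a measure $\nu$ put $\dim\nu=\inf\{\dim_H E:\nu(E)>0\}$. For a linear subspace $W$, we write $x/W$ and $\nu/W$ for orthogonal projections to $W^\perp$. The $\rho$-neighbourhood of $E$ is $N_\rho E$, and its $\rho$-covering number is $|E|_\rho$.

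### 1.1. Self-similar measures

Let $f_i(x)=r_iU_ix+z_i$ be finitely many contracting similarities of $\mathbb R^N$, with $U_i$ orthogonal. Let $\mu=\sum p_if_i\mu$ be a self-similar probability measure, with all $p_i>0$. Let $G$ be the closed group generated by the $U_i$, and $G^\circ$ its identity component. The problem is to find $\dim\pi\mu$ for a *given* linear map $\pi$.

Hochman and Shmerkin [HS] proved that $\dim\pi\mu=\min(\operatorname{rank}\pi,\dim\mu)$ when $G$ is transitive on the relevant Grassmannian and strong separation holds. Falconer and Jin [FJ] removed the separation condition. The strongest previous result I know is due to Algom and Shmerkin [AS]. They reach the same conclusion when the $G$-orbit of $\pi$ contains the osculating spaces of a nondegenerate curve, a criterion that is sharp in ranks $1$ and $N-1$. We treat all ranks and all groups.

**Theorem 1.** For every linear map $\pi:\mathbb R^N\to\mathbb R^m$,
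$$\dim\pi\mu=\min_W\big(\dim\pi W+\dim(\mu/W)\big),$$
where $W$ ranges over the $G^\circ$-invariant subspaces of $\mathbb R^N$.

**Corollary 2.**

(a) If $G^\circ$ acts irreducibly, then $\dim\pi\mu=\min(\operatorname{rank}\pi,\dim\mu)$ for every $\pi$. The same holds for the Hausdorff dimension of the attractor.

(b) For every $\pi$ and every $g\in G$, we have $\dim\pi g\mu=\dim\pi\mu$.

(c) Let $N=4$, and let $G$ contain the independent rotations of two orthogonal planes. Then $\dim\pi\mu=\min(2,\dim\mu)$ for every rank two map $\pi$ that is injective on both planes.

Part (b) solves the problem posed in [AS, §4.1]. Part (c) answers the question in [AS, §1.2] of whether dimension is preserved on an open set of planes for this group. When $G$ is finite, every subspace is invariant and Theorem 1 says nothing new.

### 1.2. Restricted projections

Let $\pi_t:\mathbb R^N\to\mathbb R^m$ be linear maps depending analytically on a point $t$ of a connected real analytic manifold. Put
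$$\operatorname{rk}W=\max_t\dim\pi_tW,\qquad \Psi(s)=\min_W\big(\operatorname{rk}W+\max(s-\dim W,0)\big),$$
where $W$ ranges over all subspaces.

**Theorem 3.** If $\mu$ is any exact-dimensional probability measure of dimension $s$, then $\dim\pi_t\mu\ge\Psi(s)$ for almost every $t$. If $X$ is Borel and $\dim_HX=\dim_PX=s$, then $\dim_H\pi_tX\ge\Psi(s)$ for almost every $t$. These bounds are sharp for every family and every $s\in[0,N]$.

Thus an analytic family satisfies Marstrand's theorem for such sets if and only if it does so for linear subspaces.

Sharp theorems for all Borel sets are known for special families. These include nondegenerate curves in $\mathbb R^3$ [PYZ, G+] and osculating spaces of nondegenerate curves in $\mathbb R^N$ [GGW]. They also include spread-out families, which are locally unconcentrated near pencils [OS, CSWZ]. Lin [Li] proved subcritical bounds for families arising from irreducible representations, and asked for an optimal theorem for general families. Theorem 3 provides one for regular sets. I do not prove it for arbitrary Borel sets.

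### 1.3. Curved Kakeya sets

Let $\Pi_t(y,w)\in\mathbb R^n$ be analytic near $\{(y,w,t)\in[0,1]^{n}\times[0,1]^n\times[0,1]\}$. Regard $t\mapsto(\Pi_t(y,w),t)$ as a curve with direction $y$. With $M$ ranging over $n\times n$ matrices, put
$$\varrho=\min_{y,w,M}\ \max_t\ \operatorname{rank}\big(\partial_y\Pi_t+\partial_w\Pi_t\,M\big).$$

**Theorem 4.** Let $X\subset[0,1]^{2n}$ be compact, with packing dimension $n$ and a set of directions of positive measure. Then the union of the corresponding curves has Hausdorff dimension at least $\varrho+1$.

These are the sticky Kakeya sets of [WZ1], with curves in place of lines. Nadjimzadah [N1, N2] reduced particular classes of curved problems to straight lines. For lines, Theorem 4 is the sticky Kakeya conjecture in all dimensions. I do not claim that case as new, since OpenAI has announced a result implying the full Kakeya conjecture (see [Ku]). That result is not used here.

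### 1.4. The main estimate and the method

All four statements follow from one estimate. Let $\Pi_t(x)\in\mathbb R^m$ be analytic near $[0,1]^N\times[0,1]$. Put
$$\pi_t^\omega=D_x\Pi_t(\omega),\qquad \operatorname{rk}W=\min_{\omega\in[0,1]^N}\max_{t\in[0,1]}\dim\pi^\omega_tW .$$

**Theorem 5.** Given $s,\beta\ge0$ and $\varepsilon>0$, there is $\eta>0$ such that the following holds for $0<\delta<\eta$. Suppose $X\subset[0,1]^N$ satisfies
$$|X\cap B(z,R)\cap N_\rho(z+W)|_\rho\le\delta^{-\eta}(R/\rho)^{\min(s,\ \operatorname{rk}W+\beta)}\tag{1}$$
for all $z$, all subspaces $W$ and all $\delta\le\rho\le R\le1$. If $E\subset X\times[0,1]$ and $|E|_\delta\ge\delta^{-s-1+\eta}$, then
$$|\{(\Pi_t(x),t):(x,t)\in E\}|_\delta\ge\delta^{-(s+1-\beta)+\varepsilon}.$$

Following [KLT, WZ1], we pass to an extremal configuration. Its fibres lie in translates of a subspace $L(t)$.

The key idea of Wang and Zakharov [WZ2, §2.1] is that comparing nearby times makes such a configuration approximately invariant under certain translations. Each translation is an increment of the slope of $L$ multiplied by a difference of two points in one fibre, and the two factors vary independently. When $L$ is a line, they deduce that its slope is locally linear. Relation (10) below is their relation for a general family.

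There are two new steps. Proposition 6 extracts differentiability from this relation for $L$ of any dimension. Proposition 11 shows that the hypotheses then reproduce themselves for $L+L'$, so that $L$ can be differentiated repeatedly. The span of all its derivatives has derivative zero, and this subspace accounts for the whole loss of dimension.

## 2. A calculus of dimensions

We use Hrushovski's coarse dimension to handle pigeonholing; see [Hr] and [BB, §2]. Work in an $\aleph_1$-saturated elementary extension of $(V_{\omega+\omega},\in,\prec)$. Here $\prec$ is a well-ordering, so choices can be made definably. In Sections 2–6, numbers, vectors, sets and functions are internal unless evidently otherwise. Dimensions, exponents and lengths of lists are standard.

Fix a positive infinitesimal $\delta$. A *base* is a countable set $A$ of internal objects containing $\delta$. For hyperfinite $Y$ put
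$$\dim Y=\operatorname{st}\frac{\log|Y|}{\log(1/\delta)},\qquad d(a\mid A)=\inf\{\dim Y:a\in Y,\ Y\text{ is }A\text{-definable}\}.$$
Only elements of finite dimension appear to the left of the bar. We suppress the current base. The standard facts are as follows.

* **(D1)** $d(a,b)=d(a)+d(b\mid a)$. Enlarging the base does not increase $d$.
* **(D2)** A nonempty definable hyperfinite set $Y$ contains a *generic* element, one with $d(a)=\dim Y$.
* **(D3)** Call $a'$ a *copy* of $a$ over $A$ if they satisfy the same formulas over $A$. For any base $B\supset A$, there is a copy with $d(a'\mid B)=d(a\mid A)$. Countably many other objects can be copied along with $a$.

Fact (D1) is pigeonholing on fibre sizes. Facts (D2) and (D3) follow from saturation, since a set cannot be covered by finitely many sets of smaller dimension.

We say that $b$ *determines* $a$ if $d(a\mid b)=0$, and that $a$ is *independent* of $b$ if $d(a\mid b)=d(a)$. Several elements are mutually independent if their dimensions add. An *independent copy over $b$* is a copy over $b$ that is independent, given $b$, of everything introduced so far. If a tuple is independent of some parameters, adding them to the base changes no dimension computed from that tuple. We also use:

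* **(D4)** If $a$ is independent of $b$, and each of them determines $z$, then $d(z)=0$.

Indeed, $d(a)=d(a\mid b,z)\le d(a\mid z)=d(a)-d(z)$.

Put $\operatorname{val}z=\operatorname{st}(\log|z|/\log\delta)$. The numbers with $\operatorname{val}\ge0$ form a ring $\mathcal O$, with maximal ideal $\mathfrak m=\{\operatorname{val}>0\}$. The quotient $\mathbf k=\mathcal O/\mathfrak m$ is an ordered field. An internal subset of $\mathcal O$ is bounded by an element of $\mathcal O$.

*Precisions* are nonnegative standard rationals. "For small $r$" means for all precisions in some interval $(0,c]$. Write $z\approx_rz'$ if $\operatorname{val}(z-z')\ge r$. Let $[z]_r$ be $z$ rounded down to the grid of mesh $\delta^r$.

If $z\approx_rz'$, then $[z]_r$ and $[z']_r$ determine each other. For $z\in\mathcal O^n$ and $u\le r$, we have $d([z]_0)=0$ and $d([z]_r\mid[z]_u)\le n(r-u)$. A subspace is rounded by rounding its orthogonal projection matrix.

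## 3. Rigidity of the additive relation

In this section, vectors inside $d(\cdot\mid\cdot)$ stand for their roundings at precision $1$, unless they have been added to the base. We write $\approx$ for $\approx_1$, and $z\equiv z'$ if $d(z-z')=0$.

Call $v\in\mathcal O^\ell$ *spread* if, for some $\gamma>0$,
$$d(v\mid\lambda,[\lambda\cdot v]_r)\le d(v)-\gamma r\qquad(|\lambda|=1,\ 0<r\le1),\tag{2}$$
where $\lambda$ is not rounded. This property survives independent extensions of the base. It has two consequences.

* **(S1)** If $T$ is a definable matrix over $\mathcal O$ and $Tv\equiv0$, then $T\approx0$. Otherwise a normalised row of $T$ contradicts (2).
* **(S2)** Any $\ell$ mutually independent copies of $v$ are linearly independent over $\mathbf k$. Otherwise some copy $v_j$ has $\lambda\cdot v_j\in\mathfrak m$, where $|\lambda|=1$ and $\lambda$ is definable from the earlier copies. This contradicts (2).

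A matrix is *clean of rank $w$* if $w$ of its singular values have valuation $0$ and the others are $\approx0$.

**Proposition 6.** Let $p\in\mathcal O^n$, $(h,g)\in[-1,1]\times\mathcal O^{n\times\ell}$ and $v\in\mathcal O^\ell$ be mutually independent. Assume that $d(h)=1$ and $v$ is spread. Let $J,C$ be definable matrices over $\mathcal O$, with $C$ clean. Suppose
$$Jg\approx hC,\qquad d(p\mid Jp)=0,\qquad d(p+gv)=d(p).$$

(a) We have $d(g/h)=0$.

(b) If $[g/h]_1$ is clean of rank $w'$, and $R$ is spanned by its $w'$ leading left singular vectors, then $d(p/R)\le d(p)-w'$.

**Proof.** We may round $p,h,g,v$. Note that $\operatorname{val}h=0$. Let $w$ be the rank of $C$ in the above sense.

**Step 1: absorption.** Call $Z$ *absorbed* if it is independent of $p$ and $d(p+Z)=d(p)$. Given the first condition, the second says that $Z$ is independent of $p+Z$. We claim that
$$Z\text{ absorbed}\ \Longrightarrow\ d(Z\mid JZ)=0.\tag{3}$$
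Indeed, $d(J(p+Z))\ge d(Jp\mid Z)=d(p)$, so $J(p+Z)$ determines $p+Z$. Hence $(p,JZ)$ determines $Z$, and independence removes $p$.

Suppose that $Z_1,Z_2$ are absorbed and $p,Z_1,Z_2$ are mutually independent. Then
$$d(Z_2\mid p+Z_1+Z_2)\ge d(Z_2\mid p+Z_2,Z_1)=d(Z_2).$$
Thus $d(p+Z_1+Z_2)=d(p+Z_1\mid Z_2)=d(p)$, and $Z_1+Z_2$ is absorbed. This is the Kaimanovich–Vershik argument.

Take independent copies $(h_j,g_j,v_j)$, $j\le2\ell$, of $(h,g,v)$ over $p$. Let $Z$ and $Z'$ be the roundings of $\sum_{j\le\ell}g_jv_j$ and $\sum_{j>\ell}g_jv_j$. By (S2), $\sum_{j\le\ell}h_jv_j$ has dimension $\ell$. Therefore $d(JZ)=w$, and (3) gives
$$d(Z)=d(Z')=d(Z+Z')=d(Z+gv)=w.\tag{4}$$

Part (b) now follows from (a). In that case $Z/R\approx0$ and $d(Z\mid p)=w'$, so $d(p)=d(p+Z)\ge d(p/R)+w'$.

It remains to prove (a). If $w=0$, then (3) gives $gv\equiv0$, and (S1) over $(h,g)$ gives $g\approx0$. So assume $w\ge1$. Multiply $J$ and $C$ on the left by the matrix whose rows are the $w$ leading left singular vectors of $C$. Both now have $w$ rows, and still $Jg\approx hC$ and $d(Z\mid JZ)=0$. We no longer use $p$.

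**Step 2: an approximately additive function.** We use the Balog–Szemerédi–Gowers theorem in the following form [TV, Ch. 2]. Suppose $Y_1,Y_2,Y_3$ are subsets of an abelian group of size at most $M$, and at least $M^2/Q$ pairs in $Y_1\times Y_2$ have their sum in $Y_3$. Then some $\Gamma\subset Y_1$ satisfies
$$|\Gamma|\ge(2Q)^{-O(1)}M,\qquad|\Gamma+\Gamma|\le(2Q)^{O(1)}M.$$

By (4), this applies to arbitrarily small definable sets containing $Z$, $Z'$ and $Z+Z'$. Saturation then gives an internal set $\Gamma$ of copies of $Z$ with $\dim\Gamma=\dim(\Gamma+\Gamma)=w$. By the Plünnecke–Ruzsa inequalities, every finitely iterated sum and difference set of $\Gamma$ has dimension $w$.

Using (D2) and (D3), replace $(Z,h,g,v)$ by a copy that is independent of $\Gamma$ and has $Z\in\Gamma$. Add $\Gamma$ to the base and put $H=\Gamma-\Gamma$. Over any extension of the base,
$$d(z\mid Jz)=0\qquad(z\in H+H+H).\tag{5}$$
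To see this, apply (3) with a generic element of $\Gamma$ over $z$ in place of $p$.

Choose a maximal set $F_0\subset[0,1)^w$ such that the translates $f+J\Gamma$, $f\in F_0$, are pairwise at distance at least $\delta$. The set $J\Gamma$ has $\delta$-covering number $\delta^{-w+o(1)}$, so comparison of volumes gives $\dim F_0=0$.

For $u\in[0,1)^w$, maximality lets us choose $\Phi(u)\in H$ with $u-J\Phi(u)$ within $\delta$ of $F_0$. Extend $\Phi$ periodically. Then $J\Phi(u)\equiv u$ on $\mathcal O^w$. By (5), over any extension of the base,
$$u_1+u_2\equiv u_3\ \Longrightarrow\ \Phi(u_1)+\Phi(u_2)\equiv\Phi(u_3).\tag{6}$$

By (4), $(h,g,v)$ is independent of $[Z+gv]_1$. Add this vector to the base. For a definable $Z_0\in\Gamma$, we then have $gv\equiv Z_0-Z\in H$. Applying (5) to $\Phi(hCv)-(Z_0-Z)$ gives
$$\Phi(hCv)\equiv gv.\tag{7}$$

Write $\Phi_a(u)=\Phi(au)$. Consider a finite combination $F=\sum c_i\Phi_{a_i}$, with $a_i,c_i\in\mathcal O$ in the base. It also satisfies (6). Call $F$ *null* if $|F([0,1]^w)|_\delta\in\mathcal O$. By (D2) and (6), this is equivalent to $F(u)\equiv0$ for all $u\in\mathcal O^w$. Null functions form an $\mathcal O$-module, and nullity does not depend on the base. We have the following test.

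* **(N)** If $F(u)\equiv0$ for one $u$ with $d(u)=w$, then $F$ is null.

Indeed, given $u'$, copy $u$ independently of $u'$. Then $u+u'$ is independent of $u'$. By (6), each of them determines $F(u')\equiv F(u+u')$. Now use (D4).

**Step 3: boundedly many test vectors.** Fix an integer $q\ge\max(w,2\ell/\gamma)$, with $\gamma$ as in (2).

*Claim.* Let $a_1,\dots,a_k\in[1,2]$ be any finite list. There is an extension $B$ of the base containing the $a_i$, numbers $b_j\in\mathcal O$ and matrices $g_{ij}\in\mathcal O^{n\times\ell}$, together with vectors $v_1,\dots,v_q$ spread over $B$, such that over $B$
$$\Phi(a_ib_jCv_j)\equiv g_{ij}v_j,\qquad d(u)=w\quad\text{for }u=\sum_{j\le q}b_jCv_j.\tag{8}$$

To prove this, add the $a_i$ to the base, after copying $(h,g,v)$ independently of them. Take independent copies $(h_i,g_i)$, $i\le k$, of $(h,g)$ over $v$. The tuple $e=([h_i/a_i-h_1/a_1]_1)_i$ has dimension at most $k-1$. Since $e$ and $h_1$ determine all the $h_i$, we get $d(h_1\mid e)=1$.

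Take an independent copy $(h_i',g_i')_i$ of $(h_i,g_i)_i$ over $(v,e)$, and put $b=(h_1-h_1')/a_1$. Then $d(b)=1$ and $a_ib\approx h_i-h_i'$. Also $v$ is independent of the two tuples jointly. By (6) and (7),
$$\Phi(a_ibCv)\equiv(g_i-g_i')v.$$

Let $(b_j,(g_{ij})_i,v_j)$, $j\le q$, be independent copies of $(b,(g_i-g_i')_i,v)$. Put $\mathbf b=(b_j)$ and $\mathbf v=(v_j)$. Since $\mathbf v$ is independent of $(\mathbf b,(g_{ij}))$, it remains to show that $d(u\mid\mathbf b)\ge w$.

Take an independent copy $\mathbf v'$ of $\mathbf v$ over $(\mathbf b,[u]_1)$. Then
$$d(\mathbf b,\mathbf v,\mathbf v')=q+2d(\mathbf v)-d(u\mid\mathbf b).$$
The $w\times q$ matrix $U$ with columns $C(v_j-v_j')$ satisfies $U\mathbf b\approx0$. Let $r$ be the minimum of $1$ and the valuation of its least singular value. Then
$$d(\mathbf b\mid\mathbf v,\mathbf v')\le q-w+wr.$$

For each precision $0<r'\le r$, there is $\lambda$ in a definable $\delta^{r'}$-net of the unit sphere with $\lambda\cdot v_j'\approx_{r'}\lambda\cdot v_j$ for all $j$. It is obtained by applying $C^{\mathsf T}$ to the last left singular vector of $U$ and normalising. We have $d(\lambda)\le\ell r'$. Apply (2) to each $v_j'$ and let $r'\to r$ to get
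$$d(\mathbf v'\mid\mathbf v)\le d(\mathbf v)-(q\gamma-\ell)r.$$
This is trivially true when $r=0$. The last three displays give $d(u\mid\mathbf b)\ge w+(q\gamma-\ell-w)r\ge w$, proving the claim.

**Step 4: the dilates of $\Phi$ are finitely generated.** Take $k=qn\ell+1$ in the claim. The $k$ vectors $(g_{ij})_j$ are linearly dependent, so $\sum_ic_ig_{ij}=0$ for all $j$, for some definable $c_i$ with $\max|c_i|=1$. By (6), (8) and (N), the function $F=\sum c_i\Phi_{a_i}$ is null.

The least value of $|F([0,1]^w)|_\delta$ over all coefficients with $\max|c_i|=1$ is an internal function of $(a_1,\dots,a_k)$. It takes values in $\mathcal O$, so it is bounded by some $\Theta\in\mathcal O$. Say that $a_k$ *depends* on $a_1,\dots,a_{k-1}$ if the bound $\Theta$ is achieved with $c_k=1$ and all $|c_i|\le1$. This relation is internal, and in every $k$-tuple some entry depends on the others.

Let $I$ be the grid of mesh $\delta$ in $[1,2]$. By symmetry and averaging, some fixed $a_1,\dots,a_{k-1}$ have a set $Y\subset I$ of dependents with $|Y|\ge|I|/k$. A maximal family of disjoint translates of $Y$ gives $I\subset F_1+Y-Y$, where $F_1\subset I$ and $|F_1|\le2k$.

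By (6), $\Phi_{a''}-\Phi_a-\Phi_{a'}$ is null whenever $a''\approx a+a'$. Write $a\in[0,1]$ as $(a+1)-1$. We obtain a new finite list $a_i\in[1,2]$ and bounded internal functions $c_i$ such that
$$\Phi_a-\sum_ic_i(a)\Phi_{a_i}\quad\text{is null for every }a\in[0,1].$$

**Step 5: linearity.** Add the functions $c_i$ to the base and apply the claim to this list. Put $g_j(a)=\sum_ic_i(a)g_{ij}$. Whenever we fix values of $a$, we copy $\mathbf v$ over $B$ independently of them and add them to the base. Then
$$\Phi(ab_jCv_j)\equiv g_j(a)v_j.$$
By (6) and (S1),
$$g_j(a+a')-g_j(a)-g_j(a')\approx0\qquad(a,a',a+a'\in[0,1]).$$
These errors form an internal set, so their supremum $\epsilon_0$ also satisfies $\epsilon_0\approx0$.

Now use the Hyers–Ulam argument. Put $\phi(a)=g_j(a)-ag_j(1)$ and $S=\sup|\phi|$. For $a\le1/2$ we have $|\phi(a)|\le(S+\epsilon_0)/2$. For $a\ge1/2$ we have $|\phi(a)|\le|\phi(1-a)|+\epsilon_0$. Hence $S\le3\epsilon_0$.

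It follows that $(\Phi_a-a\Phi)(u)\equiv0$ for the vector $u$ of (8). By (N), $\Phi_a-a\Phi$ is null for all $a\in[0,1]$. By (6) the same holds for $a\in[-1,0]$.

Return to the base and the variables of (7). Over $h$ we now have $(g/h)v\equiv\Phi(Cv)$. Take an independent copy $(h',g')$ of $(h,g)$ over $v$. Then $(g/h-g'/h')v\equiv0$ over $(h,g,h',g')$, so $g/h\approx g'/h'$ by (S1). Finally (D4) gives $d(g/h)=0$. The base extensions leading to (7) were independent of $(h,g)$, so this proves (a). ∎

Step 5 is where the argument would fail over $\mathbb C$, because of the additive map $a\mapsto\bar a$.

## 4. An extremal configuration

Fix $\Pi,s,\beta$ as in Theorem 5. A *configuration* consists of:

* a positive infinitesimal $\delta$ and a point $\omega\in[0,1]^N$;
* a set $X\subset[0,1]^N$ satisfying (1) for every standard $\eta>0$;
* a base containing $\delta,\Pi,\omega,X$;
* points $x\in X$ and $t\in[0,1]$ on the grid of mesh $\delta$, with $d(x,t)=s+1$.

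Put $y=\pi_t^\omega x$. Abbreviate $[x]_r,[y]_r,[t]_r$ to $x_r,y_r,t_r$. Our goal is the following.

**Proposition 7.** In every configuration, $d(x\mid y_1,t)\le\beta$.

We repeatedly use this consequence of (D1).

* **(E)** If $d(x_r\mid x_u,B)\le\kappa(r-u)$ for all $0\le u\le r\le c$, and $d(x_c\mid B)\ge\kappa c$, then all these inequalities are equalities.

By (1) and (E), in any configuration $x$ and $t$ are independent, $d(x_r)=sr$, and $d(t_r)=r$ for $r\le1$.

For $0\le u<r\le1$ we can *rescale to $[u,r]$*. Add $x_u$ to the base, apply $z\mapsto\delta^{-u}(z-x_u)$ to $x$ and $X$, and intersect the new $X$ with the unit cube. Then replace $\delta$ by $\delta^{r-u}$ and round $x,X,t$. The result is a configuration, since changing radii by constant factors in (1) costs only constants.

For $0\le j\le N$, let $\kappa_j$ be the supremum of $d(x\mid y_1,t,\Sigma)$ over all configurations and all affine $j$-planes $\Sigma$ with $\operatorname{dist}(x,\Sigma)\approx_10$. Then $\kappa_0=0$. Also $\kappa_j\le\kappa:=\kappa_N$, and Proposition 7 says that $\kappa\le\beta$. Rescaling gives
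$$d(x_r\mid x_u,y_r,t_r,\Sigma)\le\kappa_j(r-u)\quad\text{if }\dim\Sigma=j,\ \operatorname{dist}(x,\Sigma)\approx_r0.\tag{9}$$

**Lemma 8.** Each supremum $\kappa_j$ is attained.

**Proof.** Replacing $\Sigma$ by a nearest member of a definable $\delta$-net of planes does not decrease $d(x\mid y_1,t,\Sigma)$. Take a maximising sequence with planes from such nets. We may assume that $D_n=d(x,t,\Sigma)$ converges, say to $D$.

In the $n$th configuration, choose a definable set $Y_n$ of triples containing $(x,t,\Sigma)$ with the following properties.

* Each triple consists of a grid point of $X$, a grid point of $[0,1]$, and a plane of the net within $\delta^{1-1/n}$ of the first point.
* The fibres of $(x,t,\Sigma)\mapsto(x,t)$ have dimension at most $D_n-s-1+o(1)$.
* The image of $(x,t,\Sigma)\mapsto(y_1,t,\Sigma)$ has dimension at most $D_n-\kappa_j+o(1)$.

Necessarily $\dim Y_n\ge D_n$. Saturation gives $(\delta,\omega,X,Y)$ satisfying (1) for all standard $\eta>0$ and the limits of all these conditions. A generic triple in $Y$ has $d(x,t)=s+1$ and $d(x\mid y_1,t,\Sigma)\ge\kappa_j$. ∎

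Assume $\kappa>0$, since otherwise there is nothing to prove. Let $\ell\ge1$ be least with $\kappa_\ell=\kappa$. Fix a configuration and a plane $\Sigma$ attaining $\kappa_\ell$. Let $L_0$ be the direction of $\Sigma$, and put $B=(y_1,t,\Sigma)$. By (9) and (E),
$$d(x_r\mid x_u,B)=d(x_r\mid x_u,y_r,t_r)=\kappa(r-u).\tag{9a}$$

**Lemma 9.** The map $\pi^\omega_t$ restricted to $L_0$ is $\approx_10$. For $r\le1$, the pair $(y_r,t_r)$ determines $[L_0]_r$ and $[x/L_0]_r$.

**Proof.** Let $x^{(0)}=x$, and take independent copies $x^{(1)},\dots,x^{(\ell)}$ over $B$. The differences $x^{(i)}-x^{(0)}$ are linearly independent over $\mathbf k$. Otherwise, for some $r>0$, some $x^{(i)}$ lies within $\delta^r$ of an $(\ell-1)$-plane definable from its predecessors. Then (9) and (9a) would give $\kappa\le\kappa_{\ell-1}$.

These differences therefore span $L_0$ to precision $1$, which proves the first assertion. Moreover, the tuple $(x_r^{(i)})_i$ determines $([L_0]_r,[x/L_0]_r)$, and so does $B$. By (9a), this tuple is independent of $B$ over $(y_r,t_r)$. Apply (D4). ∎

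## 5. Differentiating the fibres

From now on $\delta$ and $t$ stay fixed. A *blow-up by $a$* adds $x_a$ to the base and replaces $x$ by $\delta^{-a}(x-x_a)$. We first blow up the extremal configuration by $1/2$. Afterwards we make finitely many further blow-ups, each as small as needed.

Throughout, $x$ and $t$ remain independent, and $d(x_r)=sr$ for small $r$. By (1), every subspace $V$ satisfies
$$d(x_r\mid[V]_r,[x/V]_r)\le(\operatorname{rk}V+\beta)r\quad\text{for small }r.\tag{H}$$
By independence, conditioning on $t$ is the same as conditioning on $t_a$ in any expression whose other entries are determined by $(x,t_a)$.

### 5.1. Two fields

Let $\mathcal F\subset\mathbf k$ consist of the classes of those $f\in\mathcal O$ such that $t_r$ determines $[f]_r$ for small $r$. It is a field, and its elements play the role of Lipschitz functions of $t$.

By rounding, we always lift elements of $\mathcal F$ to numbers determined by $t$. We lift subspaces by lifting bases, compatibly with any given inclusion. Lifts are copied along with $t$. Any finite list of algebraic identities over $\mathbf k$ holds for the lifts at small precisions. In particular, if a matrix $M$ over $\mathcal F$ has kernel $L$, then $[Mx]_r$ and $[x/L]_r$ determine each other given $t_r$, for small $r$.

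Put $\theta_a=t-t_a$. Say that $f\in\mathcal F$ has *derivative* $Df\in\mathcal F$ if
$$t_a\text{ determines }[f-(Df)\theta_a]_{2a}\quad\text{for small }a.$$
Let $\mathcal F^1$ be the set of such $f$. Since $d(t_r)=r$, we have:

* **(U)** If $b<r\le1$ and $t_b$ determines both $e$ and $[e\theta_b]_r$, then $\operatorname{val}e\ge r-b$.

Thus the derivative is unique in $\mathbf k$. As $\theta_a^2\approx_{2a}0$, the usual computations for products and reciprocals show that $\mathcal F^1$ is a field and that $D:\mathcal F^1\to\mathcal F$ is a derivation.

Let $\pi^{(i)}$ be the class of $\partial_t^i\pi_t^\omega$, and write $\pi=\pi^{(0)}$. Taylor's theorem gives $D\pi^{(i)}=\pi^{(i+1)}$. A blow-up can only enlarge these fields, and it preserves derivatives.

**Lemma 10.** Let $f\in\mathcal F$. Suppose that for every $a\in(0,c]$ there is $f^{(a)}\in\mathcal O$ such that $t_a$ determines both $f^{(a)}$ and $[f-f^{(a)}\theta_a]_{2a}$, where $c\le1/2$. Then $f\in\mathcal F^1$, and $Df\approx_af^{(a)}$ for small $a$.

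**Proof.** For $a<b<2a$ with $b\le c$, subtraction and (U) give $\operatorname{val}(f^{(b)}-f^{(a)})\ge2a-b$. Go from $a$ to $c$ in arbitrarily short steps. This yields $f^{(c)}\approx_af^{(a)}$, so the class of $f^{(c)}$ is the derivative. ∎

### 5.2. Admissible subspaces

Let $L\subset\mathbf k^N$ be defined over $\mathcal F$. Call $L$ *admissible with exponent $\kappa_L$* if there are $c,\gamma>0$ such that, for $0\le u<r\le c$ and all $e$ in the lift of $L$ with $|e|=1$,
$$d(x_r\mid x_u,t,[x/L]_r)=\kappa_L(r-u),\tag{A1}$$
$$d(x_r\mid x_u,t,[x/L]_r,e,[e\cdot x]_r)\le(\kappa_L-\gamma)(r-u).\tag{A2}$$
The choice of lift affects only $c$. Say that a subspace $K\supset L$ defined over $\mathcal F$ *captures* $L$ if $(t,[x/K]_r)$ determines $[x/L]_r$ for small $r$. Both properties survive sufficiently small blow-ups, which merely shift the interval $[u,r]$.

After the first blow-up, *$L_0$ is admissible with exponent $\kappa$, and $\ker\pi$ captures it*. To see this, write $\tilde x$ for the blown-up point.

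For $r\le1/2$, the pair $(x_{1/2},t_r)$ determines $y_r$. So Lemma 9 shows that $L_0$ is defined over $\mathcal F$ and lies in $\ker\pi$. Lemma 9 at precision $1/2+r$ shows that $[\pi^\omega_t\tilde x]_r$ and $[\tilde x/L_0]_r$ determine each other given $t$. This gives capture, and (9a) then gives (A1). Finally, the data conditioned on in (A2) define an $(\ell-1)$-plane within $O(\delta^r)$ of $\tilde x$. Hence (9) gives (A2) with $\gamma=\kappa-\kappa_{\ell-1}$.

For $L$ defined over $\mathcal F^1$, let $L^+$ be the span of a basis over $\mathcal F^1$ and its derivatives. By the Leibniz rule, this does not depend on the basis.

**Proposition 11.** Let $L\ne0$ be admissible. Suppose it is captured by a subspace $K$ defined over $\mathcal F^1$. Then $L$ is defined over $\mathcal F^1$. Moreover, after a sufficiently small blow-up:

1. $L^+$ is admissible with exponent $\kappa_L+\dim L^+-\dim L$;
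2. $L^+\cap K=L$;
3. $K+L^+$ captures $L^+$.

**Proof.** We may assume $L\neq\mathbf k^N$. Put $\sigma=s-\kappa_L$. Permute coordinates so that $L$ is the column span of $\nu=\binom If$ and the kernel of $M=(-f\ \ I)$. Let $\operatorname{pr}$ select the first $\dim L$ coordinates. Choose a matrix $P=(P_1\ \ P_2)$ over $\mathcal F^1$ with kernel $K$. Over $\mathbf k$ we have $P\nu=0$ and $P=P_2M$.

Take $a$ so small that these identities and all the hypotheses hold at precision $2a$. Require also that the singular values of $(DP)\nu$ lying in $\mathfrak m$ are $\approx_{2a}0$. Let $B$ be the base extended by
$$x_a,\quad t_a,\quad[f]_a,\quad[P]_a,\quad[DP]_a,\quad[P-(DP)\theta_a]_{2a}.$$
All of these are determined by $(x_a,t_a)$.

**The additive relation.** Let $x'$ be an independent copy of $x$ over $(t,[Mx]_{2a})$. By (A1) on $[0,2a]$ and $[a,2a]$,
$$d(x_a'\mid x,t)=d(x_a\mid t,[Mx]_{2a})=\kappa_La.$$
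Since $B$ determines $(t_a,[Mx']_a)$, we also have $d(x_a'\mid B)\le\kappa_La$. Thus $x$, $t$ and $x_a'$ are mutually independent over $B$.

Put $M_a=(-[f]_a\ \ I)$ and
$$p=\delta^{-a}M_a(x-x_a),\qquad p'=\delta^{-a}M_a(x'-x_a').$$
By (A1), $d([p]_a\mid B)=d([p']_a\mid x_a',t_a)=\sigma a$. From $Mx\approx_{2a}Mx'$ we get
$$p\approx_ap'+\delta^{-a}M(x_a'-x_a).$$
Consequently
$$d([p']_a\mid B,x_a',t)=d([p]_a\mid B,x_a',t)=\sigma a\ge d([p']_a\mid B,x_a').$$
So $t$ is independent of $B'=(B,x_a',[p']_a)$ over $B$.

Take an independent copy $(t^*,p^*)$ of $(t,p)$ over $B'$, and mark the copied lifts by stars. Put
$$h=\delta^{-a}(t^*-t),\qquad g=\delta^{-a}(f-f^*),\qquad v=\operatorname{pr}(x_a'-x_a).$$
Subtracting the two formulas for $p$ and $p^*$ gives
$$p^*\approx_ap+gv.\tag{10}$$
Since $(B',t)$ determines $[p]_a$, the elements $[p]_a,x_a',t,t^*$ are mutually independent over $B$. Also $d([p^*]_a\mid B)=d([p]_a\mid B)$.

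**The other hypotheses of Proposition 6.** We apply that proposition over $B$, with $\delta^a$ in place of $\delta$. Clearly $|h|\le1$, $g$ has entries in $\mathcal O$, and $d([h]_a\mid B)=a$. Put $J=[P_2]_a$ and $C=[DP]_a[\nu]_a$. The matrix $C$ is clean.

By the choice of $B$, we have $P^*-P\approx_{2a}(t^*-t)DP$. Hence
$$0\approx_{2a}P^*\nu^*-P\nu=(P^*-P)\nu^*+P_2(f^*-f)$$
gives $Jg\approx_ahC$.

Next, $Jp\approx_a\delta^{-a}P(x-x_a)$. Since $K$ captures $L$, the data $(B,t,[Jp]_a)$ determine $[p]_a$. Independence removes $t$.

It remains to check that $v$ is spread. Over $B$, the elements $[v]_a$ and $x_a'$ determine each other. Since $(x',t)$ is a copy of $(x,t)$, it suffices to prove
$$d(x_a\mid t_a,[M_ax]_a,\lambda,[\lambda\cdot\operatorname{pr}x]_r)\le\kappa_La-\gamma r\qquad(|\lambda|=1,\ r\le a).$$
Replace $t$ by a copy over $(x,t_a,[f]_a)$ that is independent of $\lambda$. We may then condition on $t$ instead of $t_a$. The restriction of $\lambda\cdot\operatorname{pr}$ to $L$ has norm of valuation $0$. So the bound follows from (A2) on $[0,r]$ and (A1) on $[r,a]$.

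**Differentiability.** By Proposition 6(a), $B$ determines $f^{(a)}:=-[g/h]_a$. So does $(t,t^*)$, which is independent of $B$ over $t_a$. By (D4), $t_a$ determines $f^{(a)}$. Furthermore,
$$f-f^{(a)}(t-t_a)\approx_{2a}f^*-f^{(a)}(t^*-t_a).$$
The left side is determined by $t$ and the right side by $t^*$. By (D4) again, $t_a$ determines both at precision $2a$. This holds for all small $a$, so Lemma 10 shows that $f$ has entries in $\mathcal F^1$.

**The space $L^+$.** We have $L^+=M^{-1}(\operatorname{im}Df)$. Put $w=\operatorname{rank}Df=\dim L^+-\dim L$. Fix $a$ small enough for this identity, and so that $Df$ is clean at precision $a$. Blow up by $a$. In terms of the new $x$, we have $p\approx_aMx$. Proposition 6(b) gives $d([x/L^+]_a\mid t)\le(\sigma-w)a$, that is,
$$d(x_a\mid t,[x/L^+]_a)\ge(\kappa_L+w)a.$$

Given $(x_u,t,[x/L^+]_r)$, the element $[x/L]_r$ has dimension at most $w(r-u)$. Once it too is known, $x_r$ has dimension $\kappa_L(r-u)$. These upper bounds and (E) prove (A1) for $L^+$.

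For (A2), write $e=e_1+e_2$ with $e_1\in L$ and $e_2\perp L$, and put $b=(r-u)/2$. There are two cases.

* If $|e_1|\ge\delta^b$, then once $[x/L]_r$ is known, $[e\cdot x]_r$ determines $(e_1/|e_1|)\cdot x$ at precision $u+b$. By (A2) for $L$, the second of the two costs above drops by $\gamma b$.
* If $|e_1|<\delta^b$, then $x_u$ and $[e\cdot x]_r$ determine $e_2\cdot x$ at precision $u+b$. The first cost drops by $b$.

Thus (A2) holds with $\min(\gamma,1)/2$.

Finally, put $K^+=K+L^+$ and $w_1=\dim K^+-\dim K\le w$. For small $r$,
$$(\sigma-w_1)r=d([x/K]_r\mid t)-w_1r\le d([x/K^+]_r\mid t)\le d([x/L^+]_r\mid t)=(\sigma-w)r.$$
Hence $w_1=w$, which is assertion 2. The resulting equality of dimensions is assertion 3. ∎

## 6. Proof of Theorem 5

**Proof of Proposition 7.** Put $K=\ker\pi$. Choose coordinates so that $L_0$ has a basis matrix $\nu_0$ whose first $\ell$ rows form the identity. We construct matrices $\nu_j=D^j\nu_0$ over $\mathcal F$. Let $L_j$ be the span of the columns of $\nu_0,\dots,\nu_j$. We maintain the following properties:

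* $L_j$ is admissible with exponent $\kappa+\dim L_j-\ell$;
* $L_j\cap K=L_0$;
* $K+L_j$ captures $L_j$.

The case $j=0$ was proved in §5.2. Suppose we have reached stage $j$. Differentiating $\pi\nu_0=0$ a total of $j$ times gives
$$\pi\nu_j=-\sum_{i=1}^j\binom ji\pi^{(i)}\nu_{j-i}.$$
The right side has entries in $\mathcal F^1$. Therefore $K+L_j=\pi^{-1}(\pi L_j)$ is defined over $\mathcal F^1$. By Proposition 11, so is $L_j$.

Since $L_j\cap K=L_0$, a vector of $L_j$ is uniquely specified by its image under $\pi$ and its first $\ell$ coordinates. For the columns of $\nu_j$, these data lie in $\mathcal F^1$, the first $\ell$ coordinates being $0$ or $1$. By linear algebra over the field $\mathcal F^1$, the matrix $\nu_j$ has entries in $\mathcal F^1$.

Set $\nu_{j+1}=D\nu_j$. Then $L_{j+1}=L_j^+$, and Proposition 11 gives stage $j+1$ after a blow-up.

After at most $N$ steps we reach $W=L_j$ with $W^+=W$. Put $q=\dim\pi W=\dim W-\ell$. Then $W$ is admissible with exponent $\kappa+q$.

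Writing $W$ as a graph shows that it has a basis with derivative zero. So its orthogonal projection matrix $P_W$ has derivative zero. Differentiate $\bigwedge^{q+1}(\pi P_W)=0$ repeatedly. For every $n$, the analytic function
$$F_n(\omega,t,V)=\sum_{i\le n}\big\|\partial_t^i\textstyle\bigwedge^{q+1}(\pi_t^\omega P_V)\big\|^2$$
then takes a value in $\mathfrak m$ at $(\omega,t,W)$. Here $V$ ranges over the Grassmannian of $(\dim W)$-planes.

We use two classical facts about analytic functions [BM]. First, a decreasing sequence of their zero sets stabilises on a compact set. So for large $n$, every zero $(\omega',t',V)$ of $F_n$ in our compact parameter set has all $t$-derivatives vanishing, and hence $\operatorname{rk}V\le q$.

Second, Łojasiewicz's inequality bounds the distance to this zero set by $CF_n^\theta$, for some standard $C,\theta>0$. The zero set is nonempty, since otherwise $F_n$ would be bounded below.

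Thus there is $V$ with $\operatorname{rk}V\le q$ and $V\approx_rW$ for small $r$. By (A1) and (H), $\kappa+q\le q+\beta$. ∎

**Proof of Theorem 5.** If the theorem fails, transfer gives a counterexample with $\eta$ and $\delta$ infinitesimal. Round $X$ and $E$ to the grid, put them and $\Pi$ in the base, and take a generic $(x,t)\in E$. Then
$$d(x,t)=s+1,\qquad d(x\mid[\Pi_t(x)]_1,t)\ge\beta+\varepsilon.$$

For $u\le1/2$, Taylor's theorem gives
$$\Pi_t(x)\approx_{2u}\Pi_t(x_u)+\pi_t^{x_u}(x-x_u).$$
Rescale to $[u,2u]$ and take $\omega=x_u$. Proposition 7 gives
$$d(x_{2u}\mid x_u,[\Pi_t(x)]_1,t)\le\beta u.$$
Sum over $u=2^{-1},\dots,2^{-n}$ to get $d(x\mid[\Pi_t(x)]_1,t)\le\beta+s2^{-n}$. This is a contradiction for large $n$. ∎

## 7. Proofs of Theorems 3 and 4

All objects are now standard. Fix $\Pi,s,\beta$, and let $\mu$ be a probability measure on $[0,1]^N$. Call a Borel set $X$ *$\eta$-good* if, for some $C$,
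$$C^{-1}r^{s+\eta}\le\mu(B(x,r))\le Cr^{s-\eta}\qquad(x\in X,\ 0<r\le1),\tag{11}$$
and, for all $z$, $W$ and $0<\rho\le R\le1$,
$$|X\cap B(z,R)\cap N_\rho(z+W)|_\rho\le C\rho^{-3\eta}(R/\rho)^{\operatorname{rk}W+\beta}.\tag{12}$$
By a packing argument, (11) implies
$$|X\cap B(z,R)|_\rho\lesssim\rho^{-2\eta}(R/\rho)^s.\tag{13}$$

**Lemma 12.** For each $\varepsilon>0$ there is $\eta>0$ with the following property. If $\mu$ has $\eta$-good sets of measure arbitrarily close to $1$, then $\dim\Pi_t\mu\ge s-\beta-2\varepsilon$ for almost every $t$.

**Proof.** Let $4\eta$ be the constant of Theorem 5, and let $X$ be $\eta$-good. Then (1) holds for small $\delta$. Put
$$E_\delta=\{(x,t)\in X\times[0,1]:\Pi_t\mu(B(\Pi_t(x),\delta))\ge\delta^{s-\beta-2\varepsilon}\}.$$
As $t$ ranges over one interval of length $\delta$, the corresponding points $\Pi_t(x)$ are covered by $O(\delta^{-s+\beta+2\varepsilon})$ balls of radius $\delta$. Theorem 5 therefore forces $|E_\delta|_\delta<\delta^{-s-1+4\eta}$.

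By (11), the product measure of $E_\delta$ is $O(\delta^{3\eta})$. Apply Borel–Cantelli along dyadic $\delta$, then Fubini, and let $\mu(X)\to1$. ∎

**Reduction to one parameter.** Let $\pi_t$ be a linear family on a connected analytic manifold. Its minors of all sizes span a finite-dimensional space of analytic functions. Any coordinate ball contains a finite set on which no nonzero member of this space vanishes identically.

From any point of the ball, draw a polynomial arc inside the ball that passes sufficiently near each point of this set. No nonzero member of the space vanishes identically on the arc, or on any small translate of it. By Cauchy–Binet, restriction to these arcs preserves $\operatorname{rk}W$ for all $W$. By Fubini, a Borel set that is null on all these arcs is null near the starting point. Since $t\mapsto\dim\pi_t\mu$ is Borel, it suffices to treat one-parameter families.

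**Proof of Theorem 3.** We may restrict $\mu$ to a unit cube. Take
$$\beta=s-\Psi(s)=\max_W\big(\min(s,\dim W)-\operatorname{rk}W\big).$$
Then (12) follows from (13) and the trivial bound $O((R/\rho)^{\dim W})$. Exact dimensionality gives (11), for every $\eta$, on sets of nearly full measure. Lemma 12 proves the first assertion.

For the second, assume $s>0$ and choose Frostman measures $\mu_j$ on $X$ with exponents tending to $s$. Their upper local dimensions are at most $\dim_PX=s$ almost everywhere. Lemma 12 gives $\sup_j\dim\pi_t\mu_j\ge\Psi(s)$ almost everywhere on each arc, and hence almost everywhere.

For sharpness, let $W$ attain $\Psi(s)$. If $s\le\dim W$, take an Ahlfors $s$-regular subset of $W$. Otherwise take the product of a cube in $W$ and an Ahlfors regular subset of $W^\perp$ of dimension $s-\dim W$. Every image of this set under the family has dimension at most $\Psi(s)$. ∎

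**Proof of Theorem 4.** Lift normalised Lebesgue measure on the set of directions to a measure $\mu$ on $X$, using a Borel section. Then $\mu(B(x,r))\lesssim r^n$. As $\dim_PX=n$, the measure $\mu$ is exact-dimensional of dimension $s=n$.

Suppose the projection of $W$ to the direction space has dimension $j$. Then
$$\mu(B(z,2R)\cap N_{2\rho}(z+W))\lesssim R^j\rho^{n-j}.$$
Also, some $j$-dimensional subspace of $W$ lies in the graph of a matrix $M$. Hence $\operatorname{rk}W\ge j-(n-\varrho)$.

So (11) implies (12) with $\beta=n-\varrho$. By Lemma 12, almost every horizontal slice of the union has dimension at least $\varrho$. Marstrand's slicing inequality completes the proof. ∎

## 8. Proofs of Theorem 1 and Corollary 2

Let $\mu$ be self-similar. By Feng and Hu [FH], it is exact-dimensional; let $s$ be its dimension. Normalise so that its support $S$ lies in $[0,1]^N$ and has diameter at most $1$. Logarithms are to base $2$. Let $H_n(W)$ be the entropy of $\mu/W$ on dyadic cubes of side $2^{-n}$.

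We first prove a version of the entropy averaging argument of [HS, FJ, AS] that is uniform over subspaces.

Fix $n\ge1$. Cut a random sequence of letters into *blocks*. A block is a minimal word $b$ with $r_b\le2^{-n}$ and $U_b\in G^\circ$. The blocks are independent and identically distributed. Since $G/G^\circ$ is finite, the wait for the second condition has exponential tails, uniformly in $n$. Thus
$$\chi:=\mathbb E\log(1/r_b)=n+O(1),\qquad\mathbb E\log(1/p_b)<\infty.$$

The $U_b$ generate a dense subgroup of $G^\circ$. Indeed, every word with rotation in $G^\circ$ is a product of blocks followed by one of the finitely many words of ratio greater than $2^{-n}$. So the closed subgroup they generate has finite index in the connected group $G^\circ$.

Choose points $z_b\in f_bS$ and a continuous function $\phi$ on $[0,\infty)$ with $1_{[0,5]}\le\phi\le1_{[0,6]}$. Put
$$m(b,W)=\int\phi\big(2^n\operatorname{dist}(y-z_b,W)\big)\,d\mu(y),\qquad e_n(W)=\frac1\chi\,\mathbb E\int_{G^\circ}-\log m(b,gW)\,dg.$$
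Since $p_b\le m(b,W)\le1$, the function $e_n$ is continuous. It is $G^\circ$-invariant. The usual comparison between entropies defined by balls and by cubes gives
$$e_n(W)=\frac1n\int_{G^\circ}H_n(gW)\,dg+O(1/n).\tag{14}$$

**Lemma 13.** Fix $n$ and $\eta>0$. There are events $\Omega'$ of probability arbitrarily close to $1$ with the following property. The measure $\mu'\le\mu$ coded by $\Omega'$ satisfies
$$\mu'\big(B(z,R)\cap N_\rho(z+W)\big)\le C\rho^{-\eta}(\rho/R)^{e_n(W)}\mu(B(z,2R))$$
for all $z$, $W$ and $0<\rho\le R\le1$.

**Proof.** Let $b_1,b_2,\dots$ be the blocks. Put $u_j=b_1\cdots b_j$ and
$$S_j(W)=-\sum_{i\le j}\log m(b_i,U_{u_{i-1}}^{-1}W).$$
The skew product of a Bernoulli shift by topological generators of a compact group is ergodic (Kakutani). Apply the ergodic theorem for integrable functions with values in the Banach space of continuous functions on the Grassmannians. Almost surely,
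$$S_j(W)/j\to\chi e_n(W)\quad\text{uniformly in }W.$$
Uniformity and invariance allow us to start the skew product at the identity. Also $j^{-1}\log(1/r_{u_j})\to\chi$. By Egorov's theorem, for any $\eta'>0$ there is an event $\Omega'$ of nearly full probability on which
$$|S_j(W)-j\chi e_n(W)|+|\log(1/r_{u_j})-j\chi|\le\eta'j+C\quad\text{for all }j,W.$$

Unless the desired estimate is trivial, we can choose deterministic indices $i<j\lesssim\log(1/\rho)$ such that $r_{u_i}\le R$ and $r_{u_j}\ge\rho$ on $\Omega'$, and
$$(j-i)\chi\ge\log(R/\rho)-O(\eta')\log(1/\rho)-O(1).$$

Call a word $u$ *relevant* if $r_u\ge\rho$ and $f_uS$ meets $N_\rho(z+W)$. For every $u$,
$$\sum_{b:\ ub\text{ relevant}}\frac{p_b}{m(b,U_u^{-1}W)}\le1.$$
Indeed, if the sum is nonempty then $\rho/r_u\le2^{-n}$. So all the sets $f_bS$ occurring in it lie within $2^{1-n}$ of one translate of $U_u^{-1}W$. Each denominator is therefore at least the sum of the numerators.

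Iterating this inequality gives
$$\mathbb E\big[2^{S_j(W)-S_i(W)}1_{\{u_j\text{ relevant}\}}\mid u_i\big]\le1.$$
For small $\eta'$, the conditional probability that $\Omega'$ occurs and the coded point lies in $N_\rho(z+W)$ is thus at most $C\rho^{-\eta}(\rho/R)^{e_n(W)}$.

Sum over the words $u_i$ of ratio at most $R$ for which $f_{u_i}S$ meets $B(z,R)$. Their total probability is at most $\mu(B(z,2R))$. ∎

Taking $R=1$ shows that $\dim(\mu/W)\ge e_n(W)$ for every $W$ and $n$. The dimension of a measure is at most its lower entropy dimension. So (14) and Fatou's lemma give
$$\sup_ne_n(W)\le\int_{G^\circ}\dim(\mu/gW)\,dg\le\liminf_ne_n(W).$$
Consequently
$$e(W):=\lim_ne_n(W)=\sup_ne_n(W)=\int_{G^\circ}\dim(\mu/gW)\,dg\le\dim(\mu/W).\tag{15}$$

The function $e$ is lower semicontinuous and $G^\circ$-invariant. It is also submodular:
$$e(V+W)+e(V\cap W)\le e(V)+e(W).$$
This follows from (14) and submodularity of entropy. The discretisation error depends only on the relative position of $V$ and $W$, so it is uniform under simultaneous rotation.

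**Proof of Theorem 1.** Consider the analytic family $(\pi g)_{g\in G^\circ}$. Its function $\operatorname{rk}W=\max_g\dim\pi gW$ is lower semicontinuous and invariant. It is submodular, since a generic $g$ attains the maximum for any four given subspaces.

Hence $\operatorname{rk}+e$ attains a minimum $\alpha$, and $\alpha\le e(0)=s$. By submodularity, the sum of two minimisers is a minimiser. So there is a unique largest minimiser $W_0$, and it is $G^\circ$-invariant. This device is used in [ABRS].

*Lower bound.* Fix $\varepsilon>0$ and put $\beta=s-\alpha+\varepsilon$. By compactness and (15), there is a finite set of integers $n$ such that every $W$ satisfies
$$\operatorname{rk}W+e_n(W)>\alpha-\varepsilon$$
for one of them. Given $\eta>0$, intersect the corresponding events of Lemma 13, and let $\mu'$ be the resulting measure.

By exact dimensionality and differentiation of measures, there is a set $X$ of nearly full $\mu$-measure on which both $\mu$ and $\mu'$ satisfy (11). Lemma 13 and a packing argument give
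$$|X\cap B(z,R)\cap N_\rho(z+W)|_\rho\lesssim\rho^{-3\eta}(R/\rho)^{s-e_n(W)}\le\rho^{-3\eta}(R/\rho)^{\operatorname{rk}W+\beta}.$$
Thus $X$ is $\eta$-good.

Since $\eta$ and $\varepsilon$ are arbitrary, Lemma 12 and the reduction to one parameter give $\dim\pi g\mu\ge\alpha$ for almost every $g\in G^\circ$. Now (15), applied to $\ker\pi$, gives
$$\dim\pi\mu\ge e(\ker\pi)\ge\alpha.$$

*Upper bound.* Let $W$ be $G^\circ$-invariant. Then $\operatorname{rk}W=\dim\pi W$. By (14) and (15), $H_n(W)/n\to e(W)=\dim(\mu/W)$. The entropy of $\pi\mu$ at scale $2^{-n}$ is at most $n\dim\pi W+H_n(W)+O(1)$. Hence
$$\dim\pi\mu\le\dim\pi W+\dim(\mu/W).$$
For $W=W_0$ the right side equals $\alpha$. ∎

**Proof of Corollary 2.** (a) The only invariant subspaces are $0$ and $\mathbb R^N$. For the attractor we use a result of Farkas [Fa]. It states that the attractor contains strongly separated self-similar sets, of dimension arbitrarily close to its own, whose rotation parts generate a dense subgroup of $G$. Apply the statement for measures to the natural measures on these sets.

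(b) If $W$ is $G^\circ$-invariant, its $G$-orbit is a finite set of $G^\circ$-invariant subspaces. Self-similarity gives
$$\dim(\mu/W)=\min_i\dim(\mu/U_i^{-1}W).$$
Products of the $U_i^{-1}$ act transitively on this orbit, so $\dim(\mu/W)$ is constant on it. The formula of Theorem 1 is therefore unchanged when $\pi$ is replaced by $\pi g$.

(c) Every nonzero invariant subspace contains one of the two planes, and so has a two-dimensional image. ∎
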